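\documentclass[leqno, 10pt, a4paper]{amsart}
\usepackage{amsmath, amssymb, a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremalph}{Theorem}
\newtheorem{corollaryalph}[theoremalph]{Corollary}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\OP}{\mathbb{OP}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tM}{\widetilde{M}}
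\newcommand{\psido}{$\Psi$DO}
\numberwithin{equation}{section}

\begin{document}

\title{Hearing the Topology of the Sphere.\\ Wave Traces, Shortest Geodesics, and Volumes of Zoll Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is a classical question whether the round sphere $S^n$ is determined by the spectrum of its Laplacian on functions. The answer is known only for $n\leq 6$. This paper settles the topological form of the question in all dimensions: a closed Riemannian manifold isospectral to $S^n$ is homeomorphic to $S^n$. More generally, if the eigenvalues of $\sqrt{\Delta}$ on a closed manifold agree up to $o(1)$ with those of a simply connected compact rank one symmetric space, then the manifold is simply connected, it is Zoll, and it has the integral cohomology ring of that space. Under this hypothesis the conclusion cannot be improved to an isometry, and $o(1)$ cannot be replaced by $O(1)$. The proof shows that the shortest closed geodesics do not cancel in the wave trace, and that a Zoll manifold with the cohomology of a projective space never has the volume of the sphere.
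\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
The round sphere is the basic test case of inverse spectral geometry. Given a closed connected Riemannian manifold $M$, let $0=\lambda_0(M)<\lambda_1(M)\leq\cdots$ be the eigenvalues of its Laplacian on functions, repeated according to multiplicity. If $M$ is isospectral to $S^n$ and $n\leq 6$, then $M$ is isometric to $S^n$. This was shown by Berger--Gauduchon--Mazet~\cite{BGM} and Tanno~\cite{Ta} by means of the first three heat invariants. For $n\geq 7$ the third invariant loses its positivity, and the problem has been open since 1973. Rigidity in all dimensions is known for $S^n$ if spectra on forms are added (Patodi~\cite{Pa}), for $\CP^m$ among K\"ahler manifolds (Liu--Xu~\cite{LX}), and for real projective spaces (Liu--Xu--Zhi~\cite{LXZ}). To our knowledge, for $n\geq 7$ it was not known whether a manifold isospectral to $S^n$ has to be a sphere at all, or even a homology sphere.

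In this paper we answer this topological question in every dimension, and we treat the other simply connected compact rank one symmetric spaces at the same time. We do not prove that a manifold isospectral to $S^n$ is isometric to it. That problem remains open for $n\geq 7$.

\subsection*{Novelty of the paper}
It is well known that a manifold isospectral to $S^n$ has periodic geodesic flow (see Duistermaat--Guillemin~\cite{DG}). Zelditch~\cite{Ze} obtained this from the eigenvalue multiplicities alone. By the theorem of Bott--Samelson and McCleary, the universal cover then has the cohomology ring of \emph{some} rank one symmetric space. Three difficulties lie between this and the topology of the manifold itself.

First, some geodesics may close before the common period, and their contributions to the wave trace may cancel each other. In the simply connected case Berger's conjecture predicts that there are no such geodesics, but it has been proved only for spheres~\cite{GG, RW, Di}, and here we do not know that we have a sphere. We use the equivariant Morse theory of Radeschi--Wilking~\cite{RW} to show that the \emph{shortest} closed geodesics all have the same index, which rules out cancellation.

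Second, the manifold may have a non-trivial fundamental group, and its covers have no reason to be isospectral to anything. In even dimension we exclude this by an index formula for doubled geodesics, which we borrow from~\cite[Section~6]{LXZ}. In odd dimension we use a coincidence argument on the loop space.

Third, the manifold could have the cohomology of a projective space. The leading singularities of the wave trace give the volume and the Morse index modulo~$4$, and the latter does not separate $S^{4m}$ from $\HP^m$. We therefore compute the volume of an arbitrary Zoll manifold of projective type in terms of a single integer (compare with Yang~\cite{Ya} and Reznikov~\cite{Re} for Blaschke manifolds).

\subsection*{Asymptotically isospectral manifolds}
A Riemannian manifold is \emph{Besse} if all its geodesics are closed. It is \emph{Zoll} if, in addition, all its prime closed geodesics have the same length (they need not be simple). A closed simply connected manifold $M$ is \emph{of type} $(k,m)$ if
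\begin{equation*}
 H^*(M;\Z)=\Z[x]/(x^{m+1}), \qquad \deg x=k.
\end{equation*}
By a \emph{model} we mean one of the spaces $S^n$ ($n\geq 2$), $\CP^m$, $\HP^m$ ($m\geq 2$) and $\OP^2$, with the symmetric metric whose prime closed geodesics have length $2\pi$. Their types are $(n,1)$, $(2,m)$, $(4,m)$ and $(8,2)$. We say that $M$ is \emph{asymptotically isospectral} to a model $X$ if
\begin{equation}\label{eq:asymp}
 \lim_{j\rightarrow\infty}\Big(\sqrt{\lambda_j(M)}-\sqrt{\lambda_j(X)}\Big)=0 .
\end{equation}

\begin{theoremalph}\label{thm:A}
Let $M$ be a closed connected Riemannian manifold which is asymptotically isospectral to a model $X$. The following hold.
\begin{enumerate}
 \item $M$ is simply connected.
 \item $M$ is a Zoll manifold whose prime closed geodesics have length $2\pi$.
 \item The graded rings $H^*(M;\Z)$ and $H^*(X;\Z)$ are isomorphic.
\end{enumerate}
\end{theoremalph}

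\begin{corollaryalph}\label{cor:B}
In every dimension, a closed Riemannian manifold isospectral to $S^n$ is homeomorphic to $S^n$, and one isospectral to $\CP^m$ is homotopy equivalent to $\CP^m$.
\end{corollaryalph}

For the sphere, Theorem~\ref{thm:A} is optimal in two ways. Every manifold with the dimension and volume of $S^n$ satisfies~(\ref{eq:asymp}) with $O(1)$ in place of $o(1)$, and there are non-round metrics on $S^n$ that satisfy~(\ref{eq:asymp}) (see Remark~\ref{rmk:sharp}).

\subsection*{Shortest closed geodesics}
The absence of cancellation comes from the following result, which involves no spectral assumption.

\begin{theoremalph}\label{thm:C}
Let $M$ be a Besse manifold of type $(k,m)$ and dimension $\geq 3$ whose geodesic flow has period $T$. Assume that $M$ is spin or has no closed geodesic of length $T/2$. Then every shortest closed geodesic of $M$ has Morse index $k-1$.
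\end{theoremalph}

\subsection*{Volumes of Zoll manifolds}
Weinstein~\cite{We1} showed that, if $M^n$ is Zoll with prime length $2\pi r$, then
\begin{equation}\label{eq:Weinstein}
 \Vol(M)=w(M)\,r^n\Vol(S^n),
\end{equation}
where $w(M)$ is a positive integer. For $m\geq 2$ and $0\leq j\leq m-1$, set
\begin{equation}\label{eq:J}
 J_j=\frac{2^{2m-1}}{2\pi}\int_0^{2\pi}(\cos\vartheta)^{2m-2-2j}(\sin\vartheta)^{2j+2}\,d\vartheta .
\end{equation}
These are positive integers. Given an even integer $\beta$, define
\begin{equation}\label{eq:F}
 F_m(\beta)=\sum_{j=0}^{m-1}\binom{2m-2-j}{j}(-\epsilon)^jJ_j\,\beta^{2m-2-2j}, \qquad \text{where } \epsilon=(-1)^{\beta/2}.
\end{equation}

\begin{theoremalph}\label{thm:D}
If $M$ is a Zoll manifold of type $(k,m)$ with $m\geq 2$, then $w(M)=|F_m(\beta)|$ for some even integer $\beta$. In particular, $w(M)\neq 1$.
\end{theoremalph}

The models $\CP^m$, $\HP^m$ and $\OP^2$ correspond to $|\beta|=0$, $2$ and $6$, respectively.

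\subsection*{Remaining questions}
Theorem~\ref{thm:A} reduces the isometric problem for $S^n$ to Zoll metrics on homotopy spheres. Any further progress has to use more than~(\ref{eq:asymp}), for instance the vanishing of the band invariants studied in~\cite{Ze}. We also do not know whether ``homeomorphic'' can be replaced by ``diffeomorphic'' in Corollary~\ref{cor:B}.

\subsection*{Organization of the paper}
Section~\ref{sec:Besse} gathers the facts on Besse manifolds and their loop spaces that we use. Section~\ref{sec:wave} derives the consequences of~(\ref{eq:asymp}) for the wave trace. Section~\ref{sec:short} proves Theorem~\ref{thm:C} and the first two parts of Theorem~\ref{thm:A}. Section~\ref{sec:volume} proves Theorem~\ref{thm:D}, and Section~\ref{sec:end} completes the proof of Theorem~\ref{thm:A}. Two elementary computations are postponed to Appendix~\ref{sec:app}.

\section{Besse Manifolds and Their Loop Spaces}\label{sec:Besse}
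In this section, we fix notation and state the known results on which we rely. General references are~\cite{Be, Kl}. All Riemannian manifolds are closed and connected, of dimension $n\geq 2$. Cohomology has integer coefficients unless otherwise stated.

\subsection{Periodic geodesic flows}
Let $\Phi^t$ be the geodesic flow on the unit tangent bundle $SM$, and let $\ell(M)$ be the length of a shortest non-constant closed geodesic. Suppose that $\Phi^T=\id$ for some $T>0$, which need not be the least period. The flow is then a smooth circle action. Thus, each set $\Fix(\Phi^t)$ is a finite union of closed submanifolds, and it is \emph{clean}, i.e., its tangent spaces are the kernels of $d\Phi^t-1$. The prime closed geodesics have lengths $T/b$, where $b$ ranges over a finite set of integers.

The \emph{index} of a closed geodesic is its Morse index in the free loop space. It is constant on each component of $\Fix(\Phi^t)$. We call \emph{regular} the closed geodesics of length $T$, whether they are prime or not. As $SM$ is connected, they are all freely homotopic and have the same index, which we denote by $\alpha$.

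\begin{theorem}[Bott--Samelson, McCleary; see {\cite[Theorem~7.37]{Be}}, \cite{Mc}, {\cite[\S1.6]{FLS}}]\label{thm:BS}
The fundamental group $\Gamma$ of a Besse manifold is finite, and its universal cover $\tM$ has the same type as one of the models.
\end{theorem}

\begin{lemma}[compare {\cite[\S3.2]{LXZ}}]\label{lem:deck}
Assume that $\Phi^T=\id$, and let $\widetilde{\Phi}^t$ be the geodesic flow of $\tM$.
\begin{enumerate}
 \item There is a central element $\sigma\in\Gamma$ such that $\widetilde{\Phi}^T=d\sigma$ and $\sigma^2=1$.
 \item If $n$ is even, then $|\Gamma|\leq 2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $\widetilde{\Phi}^T$ is a deck transformation of $S\tM\rightarrow SM$, and so it is of the form $d\sigma$. It commutes with $\Gamma$. The map $v\mapsto -v$ commutes with $d\sigma$ and conjugates $\widetilde{\Phi}^T$ to its inverse, so $\sigma^2=1$. If $n$ is even, then a deck transformation that fixes the generator $x$ has Lefschetz number $m+1\neq 0$, and hence is the identity. Thus, $\Gamma$ embeds into $\{\pm1\}$.
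\end{proof}

\subsection{Bott's iteration formula}
Let $c$ be a closed geodesic with linearized Poincar\'e map $P$, which is a symplectic map of a space of dimension $2n-2$. We only need the case $P^2=1$ of Bott's formula.

\begin{lemma}[see \cite{Bo, BTZ}]\label{lem:Bott}
Suppose that $P^2=1$. Then there is an integer $I$ such that
\begin{equation*}
 \ind(c^j)=\sum_{\omega^j=1}\Big(I-\frac12\dim\ker(P-\omega)\Big) \qquad \forall j\geq 1.
\end{equation*}
\end{lemma}

\subsection{The free loop space}
Let $\Lambda=H^1(\R/\Z;M)$ be the free loop space, with energy $E(c)=\int_0^1|\dot{c}|^2$. We set $\Lambda^L=\{E\leq L^2\}$. The loops in $\Lambda^L$ have length $\leq L$. We identify $M$ with the constant loops. If $L<\ell(M)$, then $\Lambda^L$ deformation retracts onto $M$, equivariantly for the rotation action of $S^1$ (see~\cite{Kl}).

Assume that $M$ is of type $(k,m)$. As $M$ is a retract of $\Lambda$, the ring $H^*(\Lambda,M)$ embeds into $H^*(\Lambda)$, and likewise for $\Lambda^L$. Let $\ev:S^1\times\Lambda\rightarrow M$ be the evaluation map, and let $\bar{x}\in H^{k-1}(\Lambda,M)$ be the integral of $\ev^*x$ over $S^1$. Any map $h:(D^j,S^{j-1})\rightarrow(\Lambda,M)$ sweeps out a sphere $\hat{h}:S^{j+1}\rightarrow M$. Here $S^{j+1}$ is obtained from $S^1\times D^j$ by collapsing the circles over $S^{j-1}$.

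\begin{lemma}\label{lem:loop}
Let $M$ be of type $(k,m)$. The following hold.
\begin{enumerate}
 \item $H_j(\Lambda,M)=0$ for $j<k-1$, and $\bar{x}:H_{k-1}(\Lambda,M)\rightarrow\Z$ is an isomorphism. Moreover, $\langle\bar{x},h\rangle=\pm\langle x,\hat{h}\rangle$ for every map $h$ as above with $j=k-1$.
 \item For $j\geq 2$ the group $\pi_j(\Lambda,M)$ is finite, unless $j=k-1$, or $k$ is even and $j=n+k-2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The fibration $\Lambda\rightarrow M$ has the constant loops as a section, and so $h\mapsto\hat{h}$ identifies $\pi_j(\Lambda,M)$ with $\pi_{j+1}(M)$. As $M$ is $(k-1)$-connected and $\pi_k(M)=H_k(M)=\Z$, the first part follows from the Hurewicz theorem. The minimal model of $\Q[x]/(x^{m+1})$ has one generator of degree $k$ and, if $k$ is even, a second one of degree $n+k-1$. This gives the second part.
\end{proof}

On a Besse manifold $E$ is a Morse--Bott function, and its critical manifolds of positive energy are the components of the sets $\Fix(\Phi^t)$, $t>0$. Each of them carries an $S^1$-equivariant \emph{negative bundle}, whose rank is the index.

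\begin{theorem}[Wilking~\cite{Wi}, Radeschi--Wilking~{\cite[Theorems B, D and Corollary C]{RW}}]\label{thm:RW}
Let $M$ be a simply connected Besse manifold of dimension $n\geq 3$.
\begin{enumerate}
 \item The index of every closed geodesic is congruent to $n+1$ modulo $2$.
 \item The negative bundle is orientable along a loop in a critical manifold if and only if the holonomies of the corresponding geodesics form a null-homotopic loop in $\operatorname{SO}(n)$. This is always the case if $M$ is spin.
 \item $E$ is perfect for the rational $S^1$-equivariant cohomology of $(\Lambda,M)$. In particular, if $L^2$ is a regular value, then $H_*^{S^1}(\Lambda^L,M;\Q)\rightarrow H_*^{S^1}(\Lambda,M;\Q)$ is injective.
\end{enumerate}
\end{theorem}

\section{The Wave Trace}\label{sec:wave}
In this section, we replace $\sqrt{\Delta}$ by a pseudodifferential operator (\psido) that has exactly the spectrum of the model, and we apply the trace formula to it. Throughout this section, $M$ is asymptotically isospectral to a model $X$ of type $(k_X,m_X)$. By Weyl's law, $M$ and $X$ have the same dimension $n$ and the same volume.

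\subsection{Correction of the spectrum}
Set $\nu=\frac14(n+k_X-2)$. The eigenvalues of $X$ are $l(l+2\nu)$, $l=0,1,\ldots$, and their multiplicities $d_l$ are given by a polynomial in $l$ (see, e.g.,~\cite{CW}). Thus, the numbers $b_j:=(\lambda_j(X)+\nu^2)^{1/2}$ belong to $\nu+\Z$, and the distribution
\begin{equation}\label{eq:model-trace}
 \sum_{j\geq 0}e^{-itb_j}=e^{-i\nu t}\sum_{l\geq 0}d_l\,e^{-ilt}
\end{equation}
is smooth on $\R\setminus 2\pi\Z$.

By Seeley's theorem on complex powers~\cite{Se}, $A:=(\Delta_M+\nu^2)^{1/2}$ is a classical \psido\ of order~$1$. It has principal symbol $|\xi|$, and its subprincipal symbol vanishes. Let $(u_j)$ be an orthonormal eigenbasis, with $Au_j=a_ju_j$. The hypothesis~(\ref{eq:asymp}) implies that $a_j-b_j\rightarrow 0$.

The following lemma is a variant of arguments in~\cite{DG, We2, CdV}.

\begin{lemma}\label{lem:correction}
The following hold.
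\begin{enumerate}
 \item The geodesic flow of $M$ satisfies $\Phi^{2\pi}=\id$.
 \item The operator $\hat{A}$ defined by $\hat{A}u_j=b_ju_j$ is a classical \psido, and $A-\hat{A}$ has order $-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Set $U=e^{-2\pi i(A-\nu)}$. The operator $K=1-U$ has eigenvalues $\kappa_j=1-e^{-2\pi i(a_j-b_j)}\rightarrow 0$, and so it is compact. If $B$ is a \psido\ of order $0$ with principal symbol $f$, then $U^{-1}BU-B$ is compact as well. By Egorov's theorem it is a \psido\ of order $0$ with principal symbol $f\circ\Phi^{2\pi}-f$. This symbol must vanish for every $f$, which gives the first part.

It follows that $U$ is a Fourier integral operator associated with the identity, i.e., a classical \psido\ of order $0$. Being compact, $K$ has order $-1$. For large $j$ we have $2\pi i(a_j-b_j)=-\log(1-\kappa_j)$. Thus, for every $N\geq 1$,
\begin{equation*}
 2\pi i\,(A-\hat{A})=\sum_{1\leq l<N}\frac1lK^l+K^NB_N+S_N,
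\end{equation*}
where $S_N$ is smoothing and $B_N$ is diagonal in the basis $(u_j)$ with bounded entries. Such an operator $B_N$ is bounded on every Sobolev space. Therefore, the difference between $2\pi i(A-\hat{A})$ and an asymptotic sum of the series $\sum K^l/l$ maps $H^s(M)$ to $H^{s+N}(M)$ for all $s$ and $N$, and hence it is smoothing. This proves the second part.
\end{proof}

From now on, regular geodesics and their index $\alpha$ refer to the period $T=2\pi$.

\subsection{The trace formula}
We use the trace formula in the following form.

\begin{theorem}[Duistermaat--Guillemin {\cite[Theorem~4.5 and \S6]{DG}}]\label{thm:DG}
Let $\hat{A}$ be a positive selfadjoint classical \psido\ on $M$ with principal symbol $|\xi|$ and zero subprincipal symbol. Let $\tau>0$ be an isolated period such that $\Fix(\Phi^\tau)$ is clean. Then, near $t=\tau$ and modulo a smooth function,
\begin{equation*}
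 \Tr e^{-it\hat{A}}=\sum_F\int_0^\infty e^{-is(t-\tau)}f_F(s)\,ds .
\end{equation*}
Here $F$ ranges over the components of $\Fix(\Phi^\tau)$, and $f_F(s)$ is a classical symbol with leading term
\begin{equation*}
 C_F\,i^{-\ind F}\Big(\frac{s}{2\pi i}\Big)^{(\dim F-1)/2}, \qquad C_F>0.
\end{equation*}
\end{theorem}

\begin{proposition}\label{prop:noncancel}
The following hold.
\begin{enumerate}
 \item If $0<\tau<2\pi$ and $\Fix(\Phi^\tau)\neq\emptyset$, then the components of $\Fix(\Phi^\tau)$ of maximal dimension do not all have the same index.
 \item We have $\alpha\equiv k_X-1 \bmod 4$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:correction}, Theorem~\ref{thm:DG} applies to $\hat{A}$ at every period, and $\Tr e^{-it\hat{A}}$ is the distribution~(\ref{eq:model-trace}). If the components of maximal dimension had the same index, then their leading terms would add up, and this distribution would be singular at $\tau$. This gives the first part. At $\tau=2\pi$ there is a single component, both for $M$ and for $X$, and the regular geodesics of $X$ have index $k_X-1$. Comparing the leading terms gives $i^{-\alpha}=i^{-(k_X-1)}$.
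\end{proof}

\begin{corollary}[compare {\cite[Section~6]{LXZ}}]\label{cor:odd}
$M$ has no closed geodesic of length $\pi$. Thus, every prime closed geodesic has length $2\pi/b$ with $b$ odd.
\end{corollary}
\begin{proof}
Let $c$ be a closed geodesic in a component $F$ of $\Fix(\Phi^\pi)$. Its Poincar\'e map satisfies $P^2=1$ and $\dim\ker(P-1)=\dim F-1$. As $c^2$ is regular, Lemma~\ref{lem:Bott} gives $\alpha=2I-(n-1)$. Thus,
\begin{equation*}
 \ind c=I-\frac12(\dim F-1)=\frac12(\alpha+n-\dim F).
\end{equation*}
The index of $F$ therefore depends only on its dimension, which contradicts Proposition~\ref{prop:noncancel}.
\end{proof}

\section{Shortest Closed Geodesics}\label{sec:short}
In this section, we prove Theorem~\ref{thm:C}. We then combine it with Proposition~\ref{prop:noncancel} to obtain simple connectivity and the Zoll property.

\subsection{The simply connected case}
The following result contains Theorem~\ref{thm:C}.

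\begin{proposition}\label{prop:shortest}
Let $M$ be as in Theorem~\ref{thm:C}. The following hold.
\begin{enumerate}
 \item Every closed geodesic of length $\ell(M)$ has index $k-1$.
 \item If $L>\ell(M)$, then $\bar{x}$ has a non-zero image in $H^{k-1}(\Lambda^L;\Q)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $F$ be a component of $\Fix(\Phi^{\ell(M)})$, and set $j=\ind F$. We claim that its negative bundle is orientable. If $M$ is spin, this is part of Theorem~\ref{thm:RW}. Otherwise $\ell(M)=T/b$ with $b$ odd. Given a loop $(c_s)$ in $F$, let $g\in\pi_1(\operatorname{SO}(n))=\Z/2$ be the class of its loop of holonomies. The holonomies of the iterates $c_s^b$ have class $bg=g$. These iterates form a loop in the manifold $SM$ of regular geodesics, which is simply connected since $n\geq 3$. Thus, $g=0$, and the claim follows from Theorem~\ref{thm:RW}.

We may assume that $\ell(M)^2$ is the only positive critical value of $E$ on $\Lambda^L$. Then, equivariantly, the pair $(\Lambda^L,M)$ is obtained by attaching to $M$ the negative disc bundles of the components of $\Fix(\Phi^{\ell(M)})$. A fiber over a point of $F$ gives a map
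\begin{equation*}
 h:(D^j,S^{j-1})\longrightarrow(\Lambda^L,M).
\end{equation*}
By the Thom isomorphism its class in $H_j^{S^1}(\Lambda^L,M;\Q)$ corresponds to the generator of $H_0^{S^1}(F;\Q)$, and so it is non-zero. By perfectness it remains non-zero in $H_j^{S^1}(\Lambda,M;\Q)$. A fortiori, $h$ is non-zero in $H_j(\Lambda,M;\Q)$.

We now use Lemma~\ref{lem:loop}. Its first part shows that $j\geq k-1\geq 1$, so we are done with the index if $j=1$. If $j\geq 2$, then $h$ has infinite order in $\pi_j(\Lambda,M)$. Hence either $j=k-1$, or $k$ is even and $j=n+k-2$. In the latter case $n$ and $j$ are both even, which Theorem~\ref{thm:RW} forbids. Thus, $j=k-1$, and $\langle\bar{x},h\rangle\neq 0$. The second part follows, since $H^*(\Lambda^L,M;\Q)$ embeds into $H^*(\Lambda^L;\Q)$.
\end{proof}

\subsection{The fundamental group}
We first compare the shortest closed geodesics of a manifold with those of its universal cover.

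\begin{lemma}\label{lem:coincidence}
Let $M$ be a Besse manifold of odd dimension with $\Gamma\neq 1$. Then every closed geodesic of length $\ell(M)$ is non-contractible.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:BS} and Lemma~\ref{lem:deck}, $\tM$ is a Besse manifold of type $(n,1)$. It is spin, since $H^2(\tM;\Z/2)=0$. Let $g\in\Gamma\setminus\{1\}$, let $\ell(\tM)<L<2\ell(\tM)$, and denote by $\Lambda^L$ the corresponding set of loops in $\tM$. Consider the map
\begin{equation*}
 \Psi:S^1\times\Lambda^L\longrightarrow\tM\times\tM, \qquad \Psi(t,c)=\big(c(0),c(t)\big).
\end{equation*}
The Poincar\'e dual of the graph of $g$ has the form $\pm x\times 1\pm 1\times x$, and it vanishes on the complement of the graph. If $\Psi$ missed the graph, then $\ev^*x$ would agree up to sign with a class pulled back from $\Lambda^L$. Integrating over $S^1$ would show that $\bar{x}$ vanishes on $\Lambda^L$, contrary to Proposition~\ref{prop:shortest}.

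Therefore, some loop of length $\leq L$ passes through two points $y$ and $gy$. It follows that $M$ has a non-contractible loop of length $\leq L/2$, and so $\ell(M)<\ell(\tM)$. As contractible closed geodesics lift to $\tM$, they have length $\geq\ell(\tM)$. This proves the result.
\end{proof}

For the rest of this section, $M$ is asymptotically isospectral to a model $X$.

\begin{proposition}\label{prop:pi1}
$M$ is simply connected.
\end{proposition}
\begin{proof}
Assume that $\Gamma\neq 1$. We claim that every shortest closed geodesic is non-contractible. For odd $n$ this is Lemma~\ref{lem:coincidence}. For even $n$ we have $\Gamma=\Z/2$. There is a non-contractible prime closed geodesic $c$, and by Corollary~\ref{cor:odd} it has a regular iterate $c^b$ with $b$ odd. This iterate is non-contractible, and hence so are all regular geodesics. As every prime closed geodesic has a regular iterate, none of them is contractible. This proves the claim.

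Every non-trivial free homotopy class contains a closed geodesic that minimizes the energy. By the claim, each closed geodesic of length $\ell(M)$ is such a minimizer, and so it has index~$0$. Proposition~\ref{prop:noncancel} then forces $\ell(M)=2\pi$. Thus, $M$ is Zoll, its regular geodesics are non-contractible, and $\alpha=0$.

If $n$ is even, then $k_X$ is even, and this contradicts the congruence $\alpha\equiv k_X-1\bmod 4$. Suppose that $n$ is odd, so that $X=S^n$. The element $\sigma$ of Lemma~\ref{lem:deck} is non-trivial. Every closed geodesic is an iterate of a regular one, so $\Gamma=\{1,\sigma\}$ and $\tM$ is Zoll with prime length $4\pi$. By~(\ref{eq:Weinstein}) we get
\begin{equation*}
 \Vol(M)=\frac12\Vol(\tM)=2^{n-1}w(\tM)\Vol(S^n)>\Vol(S^n).
\end{equation*}
This is again a contradiction, since $M$ and $S^n$ have the same volume.
\end{proof}

\begin{proposition}\label{prop:Zoll}
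$M$ is Zoll with prime length $2\pi$. If $(k,m)$ is its type, then $k\equiv k_X\bmod 4$.
\end{proposition}
\begin{proof}
Suppose that $n\geq 3$. By Proposition~\ref{prop:pi1} and Corollary~\ref{cor:odd}, Theorem~\ref{thm:C} applies with $T=2\pi$. Thus, all the components of $\Fix(\Phi^{\ell(M)})$ have index $k-1$. Proposition~\ref{prop:noncancel} then shows that $\ell(M)=2\pi$ and $k-1=\alpha\equiv k_X-1\bmod 4$.

If $n=2$, then $k=k_X=2$, and $M$ is Zoll by the theorem of Gromoll--Grove~\cite{GG}. The set $\Fix(\Phi^{\ell(M)})=SM$ is connected, and so here again $\ell(M)=2\pi$.
\end{proof}

\begin{remark}
That geodesics of index zero cannot cancel in the wave trace is a familiar observation. See, e.g., Cianci~\cite{Ci} for lens spaces.
\end{remark}

\section{Volumes of Zoll Manifolds}\label{sec:volume}
In this section, we prove Theorem~\ref{thm:D}. Throughout, $M$ is a Zoll manifold of type $(k,m)$ and even dimension $n=km\geq 4$. Set $Y=SM$, and let $\pi:Y\rightarrow M$ be the projection. The geodesic flow makes $Y$ into a principal circle bundle $q:Y\rightarrow G$ over the space of oriented geodesics. This is a closed simply connected manifold of dimension $2n-2$. Let $\mathcal{L}\rightarrow G$ be the oriented plane bundle with $S(\mathcal{L})=Y$, and let $e$ be its Euler class. The integer in~(\ref{eq:Weinstein}) is given by (see~\cite{We1}, \cite[Chapter~2]{Be})
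\begin{equation}\label{eq:w}
 w(M)=\frac12\bigg|\int_Ge^{n-1}\bigg| .
\end{equation}

\subsection{Cohomology of the space of geodesics}
The Euler class of $M$ is $\pm(m+1)x^m$. The Gysin sequence of $\pi$ therefore gives the following.
\begin{itemize}
 \item $H^j(Y)=H^j(M)$ for $j<n$, and $H^n(Y)=\Z/(m+1)$.
 \item $H^j(Y)=0$ for odd $j<n+k-1$.
 \item There is a class $\theta\in H^{n+k-1}(Y)$ whose fiber integral $\pi_!\theta$ is equal to $x$.
\end{itemize}

\begin{lemma}\label{lem:G}
The following hold.
\begin{enumerate}
 \item $H^*(G)$ is torsion-free and vanishes in odd degrees. Moreover, $H^j(G)/eH^{j-2}(G)=H^j(Y)$ for even $j$.
 \item Multiplication by $e$ is injective on $H^j(G)$ for $j\leq n+k-4$.
 \item If $m\geq 2$, then in degrees $<n$ the ring $H^*(G)$ agrees with the polynomial ring $\Z[e,v]$, where $v\in H^k(G)$ is any class such that $q^*v=\pi^*x$.
 \item If $m=1$, then $w(M)=1$.
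\end{enumerate}
\end{lemma}
\begin{proof}
We use the Gysin sequence of $q$. An induction shows that $H^j(G)=0$ for odd $j<n+k-1$. Hence, for even $j\leq n+k-2$, we have exact sequences
\begin{equation*}
 0\longrightarrow H^{j-2}(G)\stackrel{e}{\longrightarrow}H^j(G)\stackrel{q^*}{\longrightarrow}H^j(Y)\longrightarrow 0.
\end{equation*}
This gives (2) and (3). It also shows that $H^j(G)$ is free for $j<n$. Poincar\'e duality and universal coefficients then give~(1). If $m=1$, then $e^{n/2-1}$ generates $H^{n-2}(G)$, the dual group $H^n(G)$ is infinite cyclic, and $e^{n/2}$ generates a subgroup of index $2$. Thus, $\int_Ge^{n-1}=\pm2$, as in~\cite{We1}.
\end{proof}

From now on, we assume that $m\geq 2$, so that $k\in\{2,4,8\}$.

\subsection{A family of spheres}
In a model, each geodesic is a great circle in a projective line. The next lemma provides a topological substitute for these lines, in the spirit of the cycles of Bott and Samelson.

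\begin{lemma}\label{lem:spheres}
There are an oriented vector bundle $\mathcal{N}\rightarrow G$ of rank $k-1$ and a continuous map $\varphi$ from the sphere bundle $W=S(\mathcal{N}\oplus\mathcal{L})$ to $M$ with the following properties:
\begin{enumerate}
 \item[(i)] $\varphi$ agrees with $\pi$ on $Y=S(\mathcal{L})$.
 \item[(ii)] The class $z=\varphi^*x$ restricts to a generator of $H^k(S^k)$ on each fiber of $W$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first critical manifold of $E$ is $Y$, and it has index $k-1$ by Theorem~\ref{thm:C}. As $S^1$ acts freely on $Y$, the negative bundle is of the form $q^*\mathcal{N}$. The bundle $\mathcal{N}$ is orientable, since $G$ is simply connected. Equivariant Morse--Bott theory (see~\cite{Kl}) provides an equivariant map from the disc bundle $D(q^*\mathcal{N})$ to $\Lambda$, which is the inclusion on the zero section and sends the boundary below the first critical level. Using the equivariant retraction of this sublevel set onto $M$, we get an equivariant map
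\begin{equation*}
 h:\big(D(q^*\mathcal{N}),S(q^*\mathcal{N})\big)\longrightarrow(\Lambda,M).
\end{equation*}
By Lemma~\ref{lem:Bott}, the $j$-th iterates have index $j(k-1)+(j-1)(n-1)$, which is $\geq k$ for $j\geq 2$. Therefore, the restriction of $h$ to a fiber generates $H_{k-1}(\Lambda,M)$.

Define $\varphi(y)=h(y)(0)$ for $y\in D(q^*\mathcal{N})=Y\times_GD(\mathcal{N})$. This map is constant on the $S^1$-orbits in the boundary. Collapsing these orbits yields the fiberwise join of $S(\mathcal{L})$ and $S(\mathcal{N})$, which is $W$. Property~(i) is clear. On a fiber of $W$, the map $\varphi$ is the sphere swept out by a fiber of $D(q^*\mathcal{N})$, so (ii) follows from Lemma~\ref{lem:loop}.
\end{proof}

By the Leray--Hirsch theorem, $H^*(W)$ is a free $H^*(G)$-module with basis $\{1,z\}$. Thus,
\begin{equation*}
 z^2=sz-t, \qquad s\in H^k(G),\quad t\in H^{2k}(G).
\end{equation*}
Let $p=p_{k/2-1}(\mathcal{N})\in H^{2k-4}(G)$ be the top Pontryagin class, with $p=1$ for $k=2$. Let $\chi$ be the Euler class of the vertical tangent bundle of $W$, oriented so that $z$ has fiber integral $1$. Then $\chi$ has fiber integral $2$, and $\chi^2=p_{k/2}(\mathcal{N}\oplus\mathcal{L})=e^2p$ is pulled back from $G$. These two facts imply that
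\begin{equation}\label{eq:disc}
 \chi=2z-s, \qquad D:=s^2-4t=e^2p .
\end{equation}
Along $Y$ the vertical tangent bundle has a nowhere vanishing section, so $\chi|_Y=0$. Together with~(i) this gives
\begin{equation}\label{eq:restrict}
 q^*s=2\pi^*x, \qquad q^*t=\pi^*x^2 .
\end{equation}

Define polynomials in $s$ and $t$ by $h_0=1$, $h_1=s$ and $h_j=sh_{j-1}-th_{j-2}$. If we write $s=x_++x_-$ and $t=x_+x_-$, then $h_j=\sum_{i=0}^jx_+^{j-i}x_-^i$. By induction, $z^{j+1}=h_jz-th_{j-1}$. As $z^{m+1}=0$, we get $h_m=th_{m-1}=0$, and hence
\begin{equation}\label{eq:relations}
 h_m=h_{m+1}=0 \qquad \text{in } H^*(G).
\end{equation}
These are the relations of the Grassmannian of planes in $\C^{m+1}$. Give $s$ and $t$ the weights $1$ and $2$. As recalled in Appendix~\ref{sec:app}, the relations~(\ref{eq:relations}) imply that all polynomials of weight $2m-1$ vanish, and that any polynomial $f$ of weight $2m-2$ is equal to $\langle f\rangle t^{m-1}$, where
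\begin{equation}\label{eq:bracket}
 \langle f\rangle=\text{coefficient of $x_+^mx_-^{m-1}$ in } (x_+-x_-)f .
\end{equation}

The next lemma fixes the normalization of the fundamental class of $G$.

\begin{lemma}\label{lem:normalization}
We have $\displaystyle\int_Ge\,p\,t^{m-1}=\pm2$.
\end{lemma}
\begin{proof}
We use rational coefficients. Set $Z=S(\mathcal{N})\subseteq W$, and let $\eta\in H^{k-2}(Z)$ be the Euler class of its vertical tangent bundle. (If $k=2$, then $Z$ consists of two copies of $G$, on which $\eta=\pm1$.) We have
\begin{equation*}
 H^*(Z)=H^*(G)\oplus H^*(G)\eta, \qquad \eta^2=p .
\end{equation*}
The normal bundle of $Z$ in $W$ is the pullback of $\mathcal{L}$, so for a suitable orientation $\chi|_Z=e\eta$. Set $x_\pm=\frac12(s\pm e\eta)$. By~(\ref{eq:disc}) we have $x_++x_-=s$, $x_+x_-=t$ and $z|_Z=x_+$.

Let $DM$ be the unit disc bundle of $M$, and let $\mu\in H^n(DM,Y)$ be its Thom class. The image of $\mu$ in $H^n(M)$ is $\pm(m+1)x^m$, and the coboundary of $\theta$ is $\pm x\mu$. By property~(i) and homotopy extension, $\varphi$ is homotopic to a map $(W,Y)\rightarrow(DM,Y)$ that is the identity on $Y$. The space $W/Y$ is the Thom space of $\mathcal{L}$ over $Z$, so $H^j(W,Y)=H^{j-2}(Z)$. Under this identification:
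\begin{itemize}
 \item the coboundary $H^{j-1}(Y)\rightarrow H^j(W,Y)$ is, up to sign, $q_!$ followed by the pullback to $Z$;
 \item the restriction $H^j(W,Y)\rightarrow H^j(Z)$ is multiplication by $e$.
\end{itemize}
Set $\rho=q_!\theta\in H^{n+k-2}(G)$, and let $\xi\in H^{n-2}(Z)$ correspond to the pullback of $\mu$. By naturality,
\begin{equation}\label{eq:xi}
 e\,\xi=\pm(m+1)x_+^m, \qquad \rho=\pm x_+\xi .
\end{equation}

As $h_m=0$, we have
\begin{equation*}
 (m+1)x_+^m=(m+1)x_+^m-h_m=(x_+-x_-)g=e\eta g, \qquad g:=\sum_{j=0}^{m-1}(m-j)x_+^{m-1-j}x_-^j .
\end{equation*}
Multiplication by $e$ is injective on $H^{n-2}(Z)$ by Lemma~\ref{lem:G}. Therefore, (\ref{eq:xi}) gives $\xi=\pm\eta g$ and $\rho=\pm\eta x_+g$. The automorphism $\eta\mapsto-\eta$ of $H^*(Z)$ fixes $\rho$ and exchanges $x_+$ and $x_-$. Adding the last equality to its image, we get
\begin{equation*}
 2\rho=\pm\eta\sum_{j=0}^m(m-2j)x_+^{m-j}x_-^j=\pm\eta\,(x_+-x_-)R=\pm e\,p\,R .
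\end{equation*}
Here $R$ is the polynomial in $s$ and $t$ obtained by dividing the above antisymmetric sum by $x_+-x_-$. By~(\ref{eq:bracket}),
\begin{equation*}
 \langle R\,h_{m-1}\rangle=\sum_{j=0}^{m-1}(m-2j)=m .
\end{equation*}
Thus, $2\int_G\rho\,h_{m-1}=\pm m\int_Ge\,p\,t^{m-1}$. On the other hand, (\ref{eq:restrict}) gives $q^*h_{m-1}=m\,\pi^*x^{m-1}$, and so
\begin{equation*}
 \int_G\rho\,h_{m-1}=\pm m\int_Y\theta\,\pi^*x^{m-1}=\pm m\int_Mx^m=\pm m .
\end{equation*}
This proves the lemma.
\end{proof}

\subsection{Computation of the Weinstein integer}
Set $u=e^{k/2}\in H^k(G)$, and define the integer
\begin{equation*}
 \kappa=\int_Ge^{k/2-1}u\,t^{m-1}.
\end{equation*}

\begin{lemma}\label{lem:quadratic}
We have $\kappa=\pm2$. Moreover, there is an even integer $\beta$ such that
\begin{equation*}
 D=\beta su+\epsilon u^2, \qquad \epsilon=(-1)^{\beta/2}.
\end{equation*}
\end{lemma}
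\begin{proof}
By~(\ref{eq:restrict}) and Lemma~\ref{lem:G}, we have $s=2v+au$ with $a\in\Z$. As $p$ has degree $2k-4<n$, there are $b,c\in\Z$ such that
\begin{equation*}
 e\,p=e^{k/2-1}(bv+cu).
\end{equation*}
(For $k=2$ we have $b=0$ and $c=1$.) By~(\ref{eq:restrict}) we also have $t-v^2=ey$ with $y\in H^{2k-2}(G)$. Therefore, (\ref{eq:disc}) gives
\begin{equation*}
 4ey=s^2-D-4v^2=u\big((4a-b)v+(a^2-c)u\big).
\end{equation*}
By Lemma~\ref{lem:G} we may cancel one factor $e$ and compare coefficients in degree $2k-2<n$. This shows that $b\equiv 0$ and $c\equiv a^2\bmod 4$.

Set $\beta=b/2$ and $\epsilon=c-a\beta$. Then $\beta$ is even and $bv+cu=\beta s+\epsilon u$, so that $D=\beta su+\epsilon u^2$. Moreover,
\begin{equation*}
 \epsilon\equiv a^2-a\beta \bmod 4.
\end{equation*}
As $st^{m-1}=0$, Lemma~\ref{lem:normalization} gives $\epsilon\kappa=\pm2$. If $a$ were even, then $\epsilon$ would be divisible by $4$, which is impossible. Thus, $a$ is odd and $\epsilon\equiv 1-\beta\bmod 4$. In particular $\epsilon$ is odd, and so $\epsilon=\pm1$ and $\kappa=\pm2$. The congruence then means that $\epsilon=(-1)^{\beta/2}$.
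\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Lemma~\ref{lem:quadratic} gives $u^2=-\epsilon\beta s\,u+\epsilon D$. By induction, $u^{2m-1}=fu+f'$, where $f'$ is a polynomial in $s$ and $t$ of weight $2m-1$, and
\begin{equation*}
 f=\sum_{j=0}^{m-1}\binom{2m-2-j}{j}(\beta s)^{2m-2-2j}(\epsilon D)^j .
\end{equation*}
Thus, $f'=0$, and Lemma~\ref{lem:J} shows that $\langle f\rangle=F_m(\beta)$. As $e^{n-1}=e^{k/2-1}u^{2m-1}$, we get
\begin{equation*}
 \int_Ge^{n-1}=\kappa F_m(\beta)=\pm2F_m(\beta).
\end{equation*}
Together with~(\ref{eq:w}) this gives $w(M)=|F_m(\beta)|$. By Lemma~\ref{lem:not-one} this number is not $1$.
\end{proof}

\section{Proof of the Main Results}\label{sec:end}
In this section, we determine the type of $M$ and discuss the sharpness of Theorem~\ref{thm:A}.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The first two parts are Propositions~\ref{prop:pi1} and~\ref{prop:Zoll}. Let $(k,m)$ be the type of $M$. We know that
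\begin{equation*}
 km=k_Xm_X=n, \qquad k\equiv k_X\bmod 4, \qquad w(M)=w(X),
\end{equation*}
where the last equality expresses the equality of the volumes. We have to show that $k=k_X$. If $n$ is odd or $n=2$, then there is only one type, so we may assume that $n$ is even and $\geq 4$.

By Lemma~\ref{lem:G} and Theorem~\ref{thm:D}, we have $w(M)=1$ if and only if $m=1$, and likewise for $X$. Hence $m=1$ if and only if $m_X=1$. This settles the case where either $M$ or $X$ has the type of a sphere.

Otherwise $k$ and $k_X$ lie in $\{2,4,8\}$. If they were distinct, then the congruence would force $\{k,k_X\}=\{4,8\}$ and $n=16$. We have $w(\OP^2)=39$ and $w(\HP^4)=715$ (see~\cite[Chapter~2]{Be}). Moreover, $(J_0,J_1)=(1,3)$ for $m=2$, and $(J_0,\ldots,J_3)=(5,3,5,35)$ for $m=4$. Thus,
\begin{equation*}
 F_2(\beta)=\beta^2-3\epsilon, \qquad F_4(\beta)=5\big(\beta^6-3\epsilon\beta^4+6\beta^2-7\epsilon\big).
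\end{equation*}
As $39$ is not divisible by $5$, a Zoll manifold of type $(4,4)$ cannot have the volume of $\OP^2$. As neither $712$ nor $718$ is a square, a Zoll manifold of type $(8,2)$ cannot have the volume of $\HP^4$. The proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
A closed manifold isospectral to a model is connected, since $0$ is a simple eigenvalue. Therefore, Theorem~\ref{thm:A} applies. A manifold of type $(n,1)$ is a homotopy sphere, and so it is homeomorphic to $S^n$ by the solution of the Poincar\'e conjecture (Smale, Freedman, Perelman). If $M$ is of type $(2,m)$, then $x$ defines a map $M\rightarrow\CP^\infty$, which may be deformed into $\CP^m$. The resulting map is an isomorphism in cohomology, and hence a homotopy equivalence by Whitehead's theorem.
\end{proof}

\begin{remark}\label{rmk:sharp}
The hypothesis and the conclusion of Theorem~\ref{thm:A} are both sharp.
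\begin{enumerate}
 \item[(a)] If $M$ has the dimension and volume of $X$, then H\"ormander's remainder estimate~\cite{Ho} shows that $\sqrt{\lambda_j(M)}-\sqrt{\lambda_j(X)}=O(1)$. Thus, a bounded error carries no topological information.
 \item[(b)] For every $n\geq 2$ there are smooth paths of non-round Zoll metrics on $S^n$ issuing from the round metric (see~\cite[Chapter~4]{Be}). Along such a path the eigenvalues of $\sqrt{\Delta}$ lie in clusters of width $O(l^{-1})$ about the points $l+\frac12(n-1)$, locally uniformly in the parameter (see~\cite{DG, We2, CdV}). By continuity, a large eigenvalue cannot move to another cluster. These metrics therefore satisfy~(\ref{eq:asymp}).
\end{enumerate}
\end{remark}

\appendix
\section{The Grassmannian of Planes}\label{sec:app}
In this appendix, we prove the two elementary facts used in Section~\ref{sec:volume}. Let $m\geq 2$. The ring $\Z[s,t]/(h_m,h_{m+1})$ is the cohomology ring of the Grassmannian of planes in $\C^{m+1}$ (see, e.g.,~\cite[Chapter~14]{Fu}). It vanishes in weights $>2m-2$, and its part of weight $2m-2$ is freely generated by $t^{m-1}$. As $(x_+-x_-)h_j=x_+^{j+1}-x_-^{j+1}$, the functional~(\ref{eq:bracket}) vanishes on the ideal $(h_m,h_{m+1})$. It takes the value $1$ on $t^{m-1}$, so $f=\langle f\rangle t^{m-1}$ in weight $2m-2$.

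\begin{lemma}\label{lem:J}
Set $D=s^2-4t$. Then
\begin{equation*}
 \big\langle s^{2m-2-2j}(-D)^j\big\rangle=J_j, \qquad 0\leq j\leq m-1.
\end{equation*}
In particular, the numbers $J_j$ are positive integers, and $J_{m-1}=\binom{2m-1}{m-1}$.
\end{lemma}
\begin{proof}
If $f$ has weight $2m-2$, then $(x_+-x_-)f$ is antisymmetric, and so the coefficient of $x_+^mx_-^m$ in $Df=(x_+-x_-)^2f$ is $-2\langle f\rangle$. This coefficient is the mean value of $Df$ for $x_\pm=e^{\pm i\vartheta}$. For these values $s=2\cos\vartheta$ and $-D=4\sin^2\vartheta$, which gives~(\ref{eq:J}). For $j=m-1$ the mean value of $(2\sin\vartheta)^{2m}$ is $\binom{2m}{m}=2\binom{2m-1}{m-1}$.
\end{proof}

\begin{lemma}\label{lem:not-one}
If $\beta$ is an even integer, then $F_m(\beta)\neq\pm1$.
\end{lemma}
\begin{proof}
If $\beta\equiv 2\bmod 4$, then $\epsilon=-1$ and all the terms in~(\ref{eq:F}) are positive. Thus, $F_m(\beta)\geq J_{m-1}\geq 3$.

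If $\beta\equiv 0\bmod 4$, then $F_m(\beta)\equiv\pm J_{m-1}\bmod 16$. By Kummer's theorem $J_{m-1}=\binom{2m-1}{m-1}$ is even, unless $m$ is a power of $2$. In that case, we write
\begin{equation*}
 \binom{2m-1}{m-1}=\prod_{j=1}^{m-1}\Big(1+\frac{m}{j}\Big),
\end{equation*}
and we compute modulo $8$ in the ring of $2$-adic integers. The factor with $j=m/2$ is $3$. If $m\geq 4$, then the factors with $j=m/4$ and $j=3m/4$ have product $35/3\equiv 1$. All the other factors are congruent to $1$. Thus, $F_m(\beta)\equiv\pm3\bmod 8$.
\end{proof}

\end{document}
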